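# Smale orders: undecidability on a prescribed manifold, and an obstruction in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Smale asked in 1967 which partial orders occur as the order of the basic sets of a hyperbolic diffeomorphism. Every finite order is known to occur on some surface. We prove that on every fixed closed manifold of dimension at least three the problem is algorithmically unsolvable. The proof rests on an exact realisation criterion, which also determines the homotopy types of the orders that occur with mixing basic sets. We then prove a rigidity theorem for saddle basic sets of 3-manifolds. It shows that three is the only dimension greater than one in which some finite order never occurs.

## 1. Introduction

Manifolds are closed and connected, and diffeomorphisms are $C^\infty$. We call a diffeomorphism *$\Omega$-stable* if it satisfies Axiom A and has no cycles. Its *Smale order* is the partial order on its basic sets generated by
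$$\Lambda\ge\Lambda'\quad\text{if}\quad W^u(\Lambda)\cap W^s(\Lambda')\ne\emptyset .$$
Structurally stable diffeomorphisms satisfy Smale's Axioms A and B. These axioms imply $\Omega$-stability, and they make the displayed relation transitive. A poset is *connected* if its comparability graph is connected.

### Earlier results

Smale [Sm, Problem 6.6] asked which orders occur. Iakovoglou [I] proved that every finite order is realised on some surface by a diffeomorphism satisfying Axioms A and B. Barinova, Gogulina and Pochinka [BGP] also realise all connected orders on surfaces. Iakovoglou further characterised the orders of structurally stable surface diffeomorphisms whose attractors and repellers are periodic orbits. He asked whether every order is realised by a structurally stable diffeomorphism of a 3-manifold [I, §6.4, Question 4]. In these realisation theorems the manifold depends on the order.

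On a prescribed manifold, the fitted diffeomorphisms of Smale and Shub–Sullivan [SS] give structurally stable maps in every isotopy class. Wang and Wilkinson [WW] have recently obtained sharp control of their entropy. These results do not prescribe the order. In dimension three, strong restrictions on hyperbolic *attractors* are due to Grines–Zhuzhoma [GZ] and Brown [Br]. The obstruction found here concerns saddle sets.

### Results

**Theorem A.** *Fix any manifold $M$ of dimension at least $3$, for example $S^3$. No algorithm decides whether a given finite poset is the Smale order of a structurally stable diffeomorphism of $M$. The same holds for diffeomorphisms satisfying Axioms A and B, and for $\Omega$-stable diffeomorphisms.*

Theorem A follows from a realisation theorem. Let $|P|$ be the order complex of a finite poset $P$; its simplices are the chains of $P$. To leave room for basic sets of every unstable dimension, put
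$$P^{(n)}=\{(p,i)\in P\times\{0,\dots,n\}:\ i=0\text{ only if $p$ is minimal},\ \ i=n\text{ only if $p$ is maximal}\},$$
with the product order. The inequalities $(p,i)\le(p,\max(i,1))\ge(p,1)$ between order-preserving maps show that $|P^{(n)}|$ is homotopy equivalent to $|P|$.

**Theorem B.** *Let $\dim M=n\ge3$ and let $P$ be a finite connected poset. The following are equivalent.*

1. *$P^{(n)}$ is the Smale order of a structurally stable diffeomorphism of $M$ that is isotopic to the identity and has mixing basic sets.*
2. *$P^{(n)}$ is the Smale order of an $\Omega$-stable diffeomorphism of $M$ with mixing basic sets.*
3. *There is a continuous map $M\to|P|$ that is surjective on $\pi_1$.*

Every Axiom A diffeomorphism has an iterate with mixing basic sets. Theorem B and Proposition 2.1 determine the homotopy types of the Smale orders of such maps on $M$: they are exactly the finite connected complexes that receive a $\pi_1$-surjective map from $M$. On $S^3$, they are exactly the finite simply connected complexes.

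The next theorem holds on every 3-manifold, orientable or not.

**Theorem C.** *Let $f$ be an $\Omega$-stable diffeomorphism of a 3-manifold. Let $\Lambda$ be a basic set with $\dim E^u=1$ that is not an attractor. Then $W^s(\Lambda)\setminus\Lambda$ is not a disjoint union of three nonempty, relatively open, $f$-invariant sets.*

Let $X$ be the seven-element poset
$$a_1,a_2,a_3\ >\ s\ >\ b_1,b_2,b_3,$$
in which the $a_i$ are pairwise incomparable, as are the $b_i$.

**Theorem D.**

1. *Let $P$ be the Smale order of an $\Omega$-stable diffeomorphism of a 3-manifold, and let $p\in P$ be neither minimal nor maximal. Then at least one of $P_{>p}$ and $P_{<p}$ has at most two connected components.*
2. *$X$ is the Smale order of a structurally stable diffeomorphism in dimension $2$ and in every dimension $n\ge4$. It is not the Smale order of any $\Omega$-stable diffeomorphism in dimension $3$.*
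3. *All finite connected posets are realised by diffeomorphisms of $n$-manifolds satisfying Axioms A and B if and only if $n=2$ or $n\ge4$.*

In particular, the answer to Iakovoglou's question is negative, even if structural stability is weakened to $\Omega$-stability. We do not decide whether every poset is realised by a *structurally stable* diffeomorphism in some higher dimension.

Sections 2–4 prove Theorems A and B. Section 5 proves Theorems C and D.

## 2. The fundamental group of a Smale order

Let $f$ be $\Omega$-stable, with Smale order $P$ and basic sets $\Lambda_p$. We use the following standard facts [Bo, Sh].

- **(F1)** The sets $W^s(\Lambda_p)$ partition $M$, as do the sets $W^u(\Lambda_p)$. Moreover $W^s(\Lambda_p)\cap W^u(\Lambda_p)=\Lambda_p$.
- **(F2)** Every linear extension of $P$ is realised by a filtration. Hence the union of the stable sets over a down-set of $P$ is open, and so is the union of the unstable sets over an up-set.
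- **(F3)** A basic set splits into finitely many cyclically permuted pieces, each a mixing basic set of an iterate. In particular, a basic set containing a fixed point is mixing. If $\Lambda$ is mixing, each $W^s(x)$, $x\in\Lambda$, is dense in $W^s(\Lambda)$, so $W^s(\Lambda)$ is connected.

**Proposition 2.1.** *There is a $\pi_1$-surjective map from the mapping torus of $f$ to $|P|$. If the basic sets are mixing, there is a $\pi_1$-surjective map $M\to|P|$.*

*Proof.* Give $P$ the topology whose open sets are the down-sets. By McCord [Mc], the map $|P|\to P$ sending each open simplex to its least vertex is a weak homotopy equivalence. It therefore suffices to find $\pi_1$-surjective maps to $P$.

Define $w:M\to P$ by $w=p$ on $W^s(\Lambda_p)$. This map is onto, and it is continuous by (F2).

Suppose the basic sets are mixing. Each $W^s(\Lambda_q)$ is connected. If $W^u(\Lambda_q)$ meets $W^s(\Lambda_{q'})$, then the closure of $W^s(\Lambda_{q'})$ meets $\Lambda_q$. Hence each open set $O_p=w^{-1}(P_{\le p})$ is connected.

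Choose $x_p\in\Lambda_p$ for every $p$. For $q<p$, join $x_q$ to $x_p$ inside $O_p$. The image of this path lies in the contractible space $P_{\le p}$, so it is homotopic, with fixed endpoints, to the edge from $q$ to $p$. Edge loops generate $\pi_1(P)$. Thus $w$ is $\pi_1$-surjective.

In general, $w\circ f=w$, so $w$ induces a map on the mapping torus. The suspension of each $W^s(\Lambda_q)$ is connected by (F3), and the same argument applies. ∎

## 3. A construction of structurally stable maps

The next proposition is a version of the Smale–Shub–Sullivan construction that keeps track of the basic sets. We use Mañé's criterion ([Ma]; see also [PT, Proposition 4]):

> A diffeomorphism $f$ is structurally stable if and only if every tangent space is spanned by the vectors $v$ with $|Df^kv|\to0$ as $k\to+\infty$ together with those with $|Df^kv|\to0$ as $k\to-\infty$.

The use of bounded covector orbits below follows ideas of Mañé and Sacker–Sell.

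Let $g$ be the time-one map of a Morse–Smale gradient flow with critical set $C$. For $c\in C$, the symbols $W^u(c)$ and $W^s(c)$ refer to $g$, and $\operatorname{ind}c=\dim W^u(c)$.

**Proposition 3.1.** *Let $C_0\subset C$ contain all critical points of index $1,\dots,n-1$. Let $h$ be a diffeomorphism such that:*

- **(H1)** *$h$ is the identity near $C_0$.*
- **(H2)** *$h$ sends each sink outside $C_0$ into the basin of a sink in $C_0$, and $h^{-1}$ sends each source outside $C_0$ into the unstable manifold of a source in $C_0$.*
- **(H3)** *$h(W^u(c))$ is transverse to $W^s(c')$ for all $c,c'\in C$.*

*Then for all large $N$ the map $f=g^N\circ h$ has the following properties.*

1. *It is structurally stable.*
2. *Each $c\in C_0$ is a fixed point of unstable dimension $\operatorname{ind}c$, and every basic set contains a point of $C_0$.*
3. *If $c,c'\in C_0$ and $h(W^u(c))$ meets $W^s(c')$, then $W^u_f(c)$ meets $W^s_f(c')$.*

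*Proof.* For $j\in\mathbb Z$, put $F_j=h$ if $N+1$ divides $j$, and $F_j=g$ otherwise. A *trajectory* is a sequence with $x_{j+1}=F_j(x_j)$. Along a trajectory we consider vector solutions $v_{j+1}=DF_jv_j$ and covector solutions $\theta_j=\theta_{j+1}\circ DF_j$. The pairing $\theta_j(v_j)$ does not depend on $j$.

*Step 1: an estimate independent of $N$.* We claim that there is $m$ such that, for all $N\ge m$, every covector solution satisfies
$$\max_{|i-j|\le m}|\theta_i|\ge2|\theta_j|\quad\text{for all }j.\tag{1}$$

If not, take a counterexample for each $m$, shift time so that $j=0$, and normalise $|\theta_0|=1$. A subsequence converges to a nonzero bounded covector solution for a sequence of maps in which $h$ occurs at most once. This solution annihilates every vector solution that tends to zero in forward or backward time. Such vectors span the tangent space, by the Morse–Smale condition if $h$ does not occur, and by (H3) if it does. This contradiction proves (1).

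Let $L\ge1$ bound the derivatives of $g^{\pm1}$ and $h^{\pm1}$. Put $K=L^m$ and $\kappa=2^{-1/m}$. Then
$$|\theta_j|\le K\max\big(\kappa^{j-i}|\theta_i|,\ \kappa^{k-j}|\theta_k|\big)\qquad(i\le j\le k).\tag{2}$$
To see this, start at $j$ and use (1) to make jumps of length at most $m$, each at least doubling the norm. Eventually we leave the open interval $(i,k)$. We land within $m$ of $i$ after at least $(j-i)/m$ jumps, or within $m$ of $k$ after at least $(k-j)/m$ jumps.

*Step 2: structural stability.* Fix a trajectory. Let $S$ and $U$ be the spaces of covector solutions bounded in forward and in backward time, respectively. By (1), $S\cap U=0$. Letting $k\to\infty$ in (2) gives
$$|\theta_j|\le K\kappa^{j-i}|\theta_i|\qquad(\theta\in S,\ i\le j).\tag{3}$$
The symmetric estimate holds on $U$.

Let $Y$ be a complement of $S$. By compactness of its unit sphere, there is $j_0$ such that each nonzero $\theta\in Y$ has $|\theta_j|>K^2|\theta_0|$ for some $j\in[0,j_0]$. By (2) with $i=0$, we get $|\theta_k|>K|\theta_0|$ for all $k\ge j_0$. A second application of (2) gives
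$$|\theta_j|\le K\kappa^{k-j}|\theta_k|\qquad(\theta\in Y,\ j_0\le j\le k).$$
Thus $S$ contracts and $Y$ expands uniformly after time $j_0$. Since the derivatives are bounded, the angle between them stays bounded below.

Suppose a vector solution $v$ is annihilated by $S$. Any unit covector at time $k\ge j_0$ can be written as $\theta^S_k+\theta^Y_k$, with $\theta^S\in S$, $\theta^Y\in Y$ and $|\theta^Y_k|$ bounded. Its value on $v_k$ is $\theta^Y_{j_0}(v_{j_0})=O(\kappa^k)$. Hence $v_k\to0$ as $k\to+\infty$. Similarly, vectors annihilated by $U$ tend to zero in backward time.

Because $S\cap U=0$, the two annihilators span the tangent space. Mañé's criterion gives assertion 1. In particular, $f$ satisfies Axiom A and strong transversality.

*Step 3: the basic sets.* The first part of assertion 2 follows from (H1).

Along a periodic trajectory, hyperbolicity shows that $S\oplus U$ is the whole solution space. By (3), its counterpart for $U$, and duality, all periodic trajectories are hyperbolic with constants independent of $N$. The Hadamard–Perron theorem for sequences of maps [KH, §6.2] gives them local stable and unstable manifolds of uniform size. Their splittings at a given time are uniformly continuous in the point, because they are determined to any prescribed accuracy by the derivatives over a bounded time interval.

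Consequently there is $\delta>0$, independent of $N$, with the following property. If two periodic trajectories are $\delta$-close at some time $j$, then the corresponding periodic orbits of $f$ are homoclinically related.

For each $c\in C$ choose a small compact neighbourhood $B_c$ of diameter less than $\delta$. For a sink $c\notin C_0$, require that $g(B_c)\subset B_c$ and that $h(B_c)$ lie in the basin of a sink $c'\in C_0$. For large $N$, any trajectory entering $B_c$ then converges to $c'$, by (H1), and so is not periodic. Treat the sources outside $C_0$ symmetrically.

Outside $\bigcup B_c$, each application of $g$ lowers the Morse function by a definite amount. So for large $N$ every trajectory enters some $B_c$. A periodic trajectory must enter one with $c\in C_0$, and is then homoclinically related to the constant trajectory $c$. This proves assertion 2.

*Step 4: connections.* Let $x\in W^u(c)$ and $h(x)\in W^s(c')$. For large $N$, (H1) gives $f^{-k}(x)=g^{-kN}(x)$ and $f^k(x)=g^{kN}(h(x))$ for all $k\ge1$. There are finitely many pairs $(c,c')$, so assertion 3 follows. ∎

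## 4. Realisation and undecidability

In Theorem B, (1)⇒(2) is immediate and (2)⇒(3) follows from Proposition 2.1. We now assume (3) and prove (1).

### 4.1 A labelled triangulation

We use Walsh's theorem [Wa]. It states that a $\pi_1$-surjective map from a compact connected PL manifold of dimension at least three to a compact connected polyhedron is homotopic to a surjection with connected point preimages.

**Lemma 4.1.** *There are a smooth triangulation $T$ of $M$ and a labelling of its vertices by elements of $P$ such that:*

- **(a)** *adjacent vertices have comparable labels;*
- **(b)** *for each $p$, the vertices labelled $p$ span a connected subcomplex containing an $n$-simplex;*
- **(c)** *for each $p>q$, some edge has endpoint labels $p$ and $q$.*

*Proof.* Take a surjection $M\to|P|$ with connected point preimages. The preimages of the open stars of the vertices form a cover of $M$ by connected open sets $S_p$. Two of them meet exactly when their indices are comparable.

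Exhaust each $S_p$ by connected, relatively compact open subsets and replace it by a large member of the exhaustion. We keep the properties just stated, and sets with incomparable indices are now at distance greater than some $\delta>0$.

Take a smooth triangulation $T_0$ of mesh less than $\delta/3$. Choose a point in the interior of each $n$-simplex, and assign it to some $p$ for which it lies in $S_p$. For each $p>q$, choose a further point $z_{pq}\in S_p\cap S_q$. Take all these points distinct.

Since $n\ge3$, general position gives PL trees $\Gamma_p\subset S_p$ with the following properties. The tree $\Gamma_p$ contains the points assigned to $p$. The point $z_{pq}$ is a leaf of both $\Gamma_p$ and $\Gamma_q$. The trees are otherwise disjoint. Enlarge each $\Gamma_p$ by attaching a small $n$-simplex inside $S_p$ that misses the others.

Subdivide $T_0$ so that the $\Gamma_p$ are subcomplexes, and let $T$ be the barycentric subdivision of the result. Label the vertices of $\Gamma_p$ by $p$, giving each shared vertex $z_{pq}$ the label $p$. The vertices with any one label form a connected graph, and (c) holds.

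In each $n$-simplex of $T_0$, the interior vertices of $T$ span a connected graph containing a labelled vertex. Label the remaining interior vertices one at a time, each time copying the label of an interior neighbour. Every vertex still unlabelled lies on the boundary of such a simplex and has an interior neighbour. Copy that neighbour's label.

Copying preserves connectedness, so (b) holds. Each vertex labelled $p$ lies in a simplex of $T_0$ meeting $S_p$. The choice of mesh therefore gives (a). ∎

Take the handle decomposition associated with $T$, and a corresponding Morse–Smale gradient flow with time-one map $g$. There is one critical point $c_\sigma$, of index $\dim\sigma$, for each simplex $\sigma$. The handle of a simplex is attached only to handles of its faces, so an orbit can run from $c_\sigma$ to $c_\tau$ only if $\tau$ is a face of $\sigma$. Such an orbit exists if $\tau$ is a face of codimension one, because the incidence number is $\pm1$.

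By (a), the vertex labels of $\sigma$ form a chain. Let $\ell(c_\sigma)$ be the largest. Define $a,w:M\to P$ by
$$a=\ell(c)\ \text{ on }W^u(c),\qquad w=\ell(c)\ \text{ on }W^s(c).$$
Then $a(x)\ge w(x)$ for all $x$. Put
$$A_p=\{a\le p\},\qquad O_p=\{w\le p\},\qquad D_p=\{a\ge p\ge w\}.$$
Since labels do not increase along connecting orbits, $A_p$ is a compact attracting set of $g$ with open basin $O_p$. Symmetrically, $\{a\ge p\}$ is open. Hence $D_p$ is open.

**Lemma 4.2.** *All critical points labelled $p$ lie in one component $G_p$ of $D_p$. If $p>q$, then $G_p\cap G_q\ne\emptyset$.*

*Proof.* An orbit joining two critical points labelled $p$ lies in $D_p$. A simplex labelled $p$ has a vertex labelled $p$, and we can descend to that vertex through codimension-one faces containing it. By (b), the vertices labelled $p$ are connected through edges labelled $p$. This proves the first assertion.

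For the second, take an edge as in (c). The orbit from its critical point to its vertex labelled $q$ has $a=p$ and $w=q$. It therefore lies in both $G_p$ and $G_q$. ∎

### 4.2 The diffeomorphism $h$

Let $C_0$ consist of all critical points of index $1,\dots,n-1$, one sink labelled $p$ for each minimal $p$, and one source labelled $p$ for each maximal $p$. By (b), the map
$$\phi(c)=(\ell(c),\operatorname{ind}c)$$
sends $C_0$ onto $P^{(n)}$.

We list finitely many pairs $(x,y)$ for which we want $h(x)=y$.

1. Let $c\ne c'$ in $C_0$ satisfy $\phi(c)\ge\phi(c')$. Then $\operatorname{ind}c\ge1$ and $\operatorname{ind}c'\le n-1$. Choose $x\in W^u(c)$ close to $c$, and $y\in W^s(c')$ close to $c'$.
2. For each sink $c\notin C_0$, take $x=c$, and take $y$ close to a sink of $C_0$ with label at most $\ell(c)$.
3. For each source $c\notin C_0$, take $y=c$, and take $x$ close to a source of $C_0$ with label at least $\ell(c)$.

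Choose all these points distinct and outside $C_0$. Each pair has $x\in G_p$ and $y\in G_q$ for some $p\ge q$.

By Lemma 4.2, we can join $x$ to a point $z\in G_p\cap G_q$ inside $G_p$, and then join $z$ to $y$ inside $G_q$. Since $n\ge3$, the resulting arcs, one for each pair, can be taken embedded, pairwise disjoint and disjoint from $C_0$.

For each pair, push $x$ to $z$ by an isotopy supported in a thin neighbourhood, inside $G_p$, of the first half of the arc. Then push $z$ to $y$ in the same way inside $G_q$. Keep the supports for different pairs disjoint from one another and from $C_0$.

For a pair of the first kind, end the second push with a rotation supported near $y$ that makes the image of $T_xW^u(c)$ transverse to $T_yW^s(c')$. This is possible because $\operatorname{ind}c\ge\operatorname{ind}c'$.

Let $h$ be the composition of all the pushes. It satisfies (H1) and (H2). We claim that
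$$a(u)\ge w(h(u))\quad\text{for all }u\in M.\tag{4}$$
If $u$ is not moved, this is the inequality $a\ge w$. If it is moved by one push, then $u$ and $h(u)$ lie in the same $D_p$. If it is moved by both pushes of a pair, then $a(u)\ge p\ge q\ge w(h(u))$. This proves (4).

Condition (4) is equivalent to $h(A_p)\subset O_p$ for all $p$, so it survives small perturbations of $h$. So do (H2) and the transverse intersections just created.

It remains to arrange (H3). Let $E$ be a union of small closed balls around the points of $C_0$, on which $h$ is the identity. Take finitely many vector fields spanning $TM$, and multiply them by a smooth function whose zero set is $E$. Compose $h$ with their flows for small times. By parametric transversality, almost every choice of times gives (H3) outside $E$. On $E$, (H3) is the Morse–Smale condition. The perturbed map, still called $h$, satisfies (H1)–(H3) and (4).

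### 4.3 End of the proof of Theorem B

Let $f=g^Nh$ with $N$ large. It is isotopic to the identity. By Proposition 3.1 it is structurally stable, and each basic set contains a fixed point from $C_0$ and is therefore mixing. Write $\Lambda(c)$ for the basic set containing $c\in C_0$. It suffices to prove
$$\Lambda(c)\ge\Lambda(c')\iff\phi(c)\ge\phi(c').$$

The implication from right to left follows from the pairs of the first kind and Proposition 3.1(3).

For the converse, choose for each $p$ a compact neighbourhood $Q_p\subset O_p$ of $A_p$ with $h(Q_p)\subset O_p$. Since $A_p$ attracts compact subsets of $O_p$ under $g$, we have $f(Q_p)\subset Q_p$ for large $N$. Hence $W^u_f(c)\subset Q_{\ell(c)}$.

If $\Lambda(c)\ge\Lambda(c')$, the inclination lemma gives $c'\in\overline{W^u_f(c)}\subset O_{\ell(c)}$. Thus $\ell(c')\le\ell(c)$. Strong transversality gives $\operatorname{ind}c'\le\operatorname{ind}c$. The Smale order of $f$ is therefore $P^{(n)}$. ∎

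### 4.4 Proof of Theorem A

Fix $r$ such that $\pi_1(M)$ is generated by $r$ elements. From a finite presentation of a group $G$, one can compute a finite connected simplicial complex whose fundamental group is the free product of $r+2$ copies of $G$. Let $P$ be its face poset, so that $|P|$ is its barycentric subdivision.

If $G$ is trivial, a constant map $M\to|P|$ is $\pi_1$-surjective. By Theorem B, $P^{(n)}$ is the Smale order of a structurally stable diffeomorphism of $M$.

If $G$ is nontrivial, Grushko's theorem shows that $\pi_1|P^{(n)}|$ needs at least $r+2$ generators. The fundamental group of any mapping torus of $M$ is generated by $r+1$ elements. By Proposition 2.1, $P^{(n)}$ is not the Smale order of any $\Omega$-stable diffeomorphism of $M$, whether or not its basic sets are mixing.

An algorithm for any of the three classes in Theorem A would thus decide whether $G$ is trivial. This contradicts the Adian–Rabin theorem [LS]. ∎

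## 5. Saddle sets in dimension three

We prove Theorem C by contradiction. Suppose
$$W^s(\Lambda)\setminus\Lambda=V_1\sqcup V_2\sqcup V_3,$$
with each $V_i$ nonempty, relatively open and invariant. Call $i$ the *colour* of the points of $V_i$.

By invariance, every colour occurs in the stable set of every mixing piece of $\Lambda$. Passing to an iterate and to one piece, we may assume that $\Lambda$ is mixing. It is infinite, since otherwise $W^s(\Lambda)\setminus\Lambda$ would be a punctured plane.

The boundary of a neighbourhood of $\Lambda$ cuts the stable planes in curves governed by an interval exchange. We will use this to show that noncompact curves of all three colours come close together with positive frequency. A counting argument, adapted from Burton and Keane's argument in percolation [BK], will show that this is impossible in a plane.

### 5.1 The stable lamination

Put $\mathcal L=W^s(\Lambda)$, with the topology induced from $M$. Its *leaves* are the planes $W^s(x)$, $x\in\Lambda$. Distances and balls are measured inside leaves. We record the standard facts that we need.

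**Local structure.** Intersecting $\mathcal L$ with the first term of a filtration that contains $\Lambda$ gives a compact neighbourhood $N_0$ of $\Lambda$ in $\mathcal L$. It satisfies
$$f(N_0)\subset N_0,\qquad\bigcap_{k\ge0}f^k(N_0)=\Lambda .$$
The interiors of the sets $f^{-k}(N_0)$ exhaust $\mathcal L$. For large $k$, the set $f^k(N_0)$ lies in the union $W^s_\varepsilon(\Lambda)$ of the local stable discs [Bo, Ch. 3]. In particular, each compact subset of $\mathcal L$ lies within bounded distance of $\Lambda$.

By local product structure, $\mathcal L$ is a lamination. It has open boxes $D\times T$, where $D$ is a 2-disc and $T$ is a compact, relatively open subset of the intersection of $\Lambda$ with an unstable arc. The set $T$ is totally disconnected. Otherwise $\Lambda$ would contain a local unstable manifold and would be an attractor [Bo, Lemma 4.9].

Since leaves are simply connected, a compact subset of a leaf can be pushed to all nearby leaves. Density of the leaves and compactness of $\Lambda$ give:

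> **(R)** For every nonempty open $O\subset\mathcal L$ there is $R$ such that every ball of radius $R$ centred on $\Lambda$ meets $O$.

For fixed $R$, forward iteration shrinks these balls uniformly. Applying (R) to the invariant sets $V_i$, we see that every ball centred on $\Lambda$, however small, contains all three colours.

**Measures.** Let $\lambda=e^{h_{\rm top}(f|\Lambda)}>1$. By Ruelle and Sullivan [RS], the unstable and stable leaves carry locally finite measures $\mu^u$ and $\mu^s$. Their supports are the intersections of the leaves with $\Lambda$. They are invariant under stable and unstable holonomy respectively, and
$$\mu^u(fA)=\lambda\mu^u(A),\qquad\mu^s(f^{-1}A)=\lambda\mu^s(A).$$
By holonomy invariance and compactness, balls of any fixed radius centred on $\Lambda$ have measure bounded above and below by positive constants. Together with the scaling, this rules out atoms.

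Call a union of leaves *null* if it meets every transversal $T$ in a $\mu^u$-null set. This notion is invariant under $f^{\pm1}$. The union of the leaves through a null subset of a transversal is null, because it is described on transversals by countably many holonomy maps.

### 5.2 Boundary curves

**Lemma 5.1.** *There is a continuous function $\psi:\mathcal L\to\mathbb R$, smooth on leaves and with continuous leafwise derivative, such that $\psi<0$ on $\Lambda$, the set $\{\psi\le0\}$ is compact, and $0$ is a regular value on every leaf.*

*Proof.* Start with a smooth function on $M$ equal to $-1$ near $\Lambda$ and to $1$ outside a small neighbourhood of $\Lambda$. Cover the compact set $\{|\psi|\le\frac12\}\subset\mathcal L$ by finitely many compact sets $Q$, each contained in a box $D\times T$. We treat them one at a time.

For each $t\in T$, Sard's theorem gives an arbitrarily small constant $c$ such that $\psi+c$ has no critical zero on $Q\cap(D\times\{t\})$. The same constant works for nearby $t$. Since $T$ is compact and totally disconnected, we may choose $c=c(t)$ locally constant. Add $\beta\,c(t)$ to $\psi$, where $\beta$ is a bump function supported in the box and equal to $1$ near $Q$.

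Make each change small enough to preserve the regularity already obtained, and keep the total change below $\frac12$. ∎

Let $Z=\{\psi=0\}$. It is a compact one-dimensional lamination disjoint from $\Lambda$. In each leaf of $\mathcal L$ it is a locally finite disjoint union of simple closed curves and properly embedded copies of $\mathbb R$. We call these *circles* and *lines*. Each has a single colour.

We use two classical facts about an exchange of finitely many intervals [KH, §14.5]. Its periodic points have bounded periods. Its nonperiodic points form, up to a null set, finitely many ergodic components for Lebesgue measure. Exchanges with flips reduce to the oriented case by passing to a double cover.

**Lemma 5.2.**

1. *The circles have bounded length. Consequently the union of the lines is open in $Z$.*
2. *Let $E_1,E_2,\dots$ be disjoint Borel subsets of $Z$, each a union of lines. For all but finitely many $j$, the union of the leaves of $\mathcal L$ meeting $E_j$ is null.*

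*Proof.* Consider the unit-speed flow on the space of unit tangent vectors to $Z$. Choose a cross-section $\Sigma$ consisting of the central transversals of finitely many flow boxes covering this space. They can be made disjoint by subdividing them into clopen pieces and sliding these along the curves. Each is identified with a set $T$ as above, so $\Sigma$ is an ordered Cantor set carrying the measure $\mu^u$.

The return time is continuous and bounded. The return map $\rho$ is a homeomorphism, locally given by stable holonomy, so it preserves $\mu^u$. It is locally monotone, because stable discs are disjoint and have codimension one in $M$. By compactness, $\Sigma$ splits into finitely many clopen order intervals, each mapped monotonically onto an order interval.

In the coordinate $t\mapsto\mu^u\{t'\le t\}$, the map $\rho$ is therefore, outside a countable set, an exchange of finitely many intervals, possibly with flips. The $E_j$ give disjoint invariant sets of nonperiodic points. Only finitely many can have positive measure, which proves assertion 2.

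Let $z\in\Sigma$ have least period $k$. Near $z$, the map $\rho^{2k}$ is increasing, preserves $\mu^u$ and fixes $z$. It thus fixes all but countably many nearby points. Sufficiently close to $z$ these points have least period at least $k$, and they form a set of positive measure. Hence $k$ is bounded by the largest period of the interval exchange.

So the circles have bounded length, and the set of periodic points of $\rho$ is closed. This proves assertion 1. ∎

By Lemma 5.2(1), one fixed iterate $f^k$ sends every circle into a local stable disc. It also sends the disc bounded by that circle in its leaf into the same local stable disc. Thus there is a compact set $N_1\subset\mathcal L$ containing $\{\psi\le0\}$ and all discs bounded by circles.

### 5.3 Lakes

A *lake* is a component of $W\setminus\Lambda$, where $W$ is a leaf. Each lake has a single colour. For $z\in\mathcal L\setminus\Lambda$ define the integer
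$$d(z)=\min\{k\in\mathbb Z:f^k(z)\in N_0\}.$$
Then $d(f^{-1}z)=d(z)+1$, and $d$ is bounded above on $N_1\setminus\Lambda$.

The *depth* of a lake is the supremum of $d$ on it, an element of $\mathbb Z\cup\{\infty\}$. Pushing paths to nearby leaves shows that the union of the lakes of depth greater than $j$ is open. Hence depth is a Borel function.

**Lemma 5.3.** *A lake containing a point outside $N_1$ contains a line.*

*Proof.* Let $z$ be such a point, in the leaf $W$. For each $i$, the open set $V_i\setminus N_1$ is nonempty, by invariance of $V_i$. Since $W$ is dense, it contains a point $z'\notin N_1$ whose colour differs from that of $z$.

Let $Y$ be the closure in $W$ of the component of $W\setminus Z$ containing $z$. It is connected and $\psi\ge0$ on it, so it lies in the lake of $z$. In particular $z'\notin Y$.

Every boundary curve of $Y$ separates the plane $W$, so one of them separates $z$ from $z'$. It cannot be a circle, since neither point lies in $N_1$. It is therefore a line, and it lies in the lake of $z$. ∎

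**Lemma 5.4.** *There is a leaf in which every lake contains a line.*

*Proof.* Let $E_j$ be the union of the lines lying in lakes of depth exactly $j$. These are disjoint Borel sets. For large $j$, Lemma 5.3 shows that every lake of depth $j$ meets $E_j$.

By Lemma 5.2(2), there is therefore a $j$ for which the leaves containing a lake of depth $j$ form a null set. Applying powers of $f$ gives the same conclusion for every $j\in\mathbb Z$.

So, outside a null set of leaves, every lake has infinite depth. By Lemma 5.3, each such lake contains a line. ∎

### 5.4 Tripods

A *tripod* is a subset of a leaf consisting of a closed disc $D\subset\{\psi<0\}$ and three paths $\gamma_i\subset V_i$, $i=1,2,3$, each running from $D$ to a line.

Tripods exist. In the leaf given by Lemma 5.4, take a small disc around a point of $\Lambda$. It meets lakes of all three colours, and each of these lakes contains a line.

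A tripod can be pushed to a tripod in every nearby leaf. Indeed, $\{\psi<0\}$ and the $V_i$ are open, the curves of $Z$ vary continuously with the leaf, and the union of the lines is open in $Z$. By (R), we obtain:

> There is $R$ such that every ball of radius $R$ centred on $\Lambda$ contains a tripod. $\qquad(5)$

**Lemma 5.5.** *If a subset of a leaf contains $t$ disjoint tripods and meets $e$ lines, then $t\le2e$.*

*Proof.* Stop each path $\gamma_i$ at its first point on a line. Each tripod then contains an embedded tree with three endpoints, which meets the lines only at those endpoints. The three lines have different colours, so they are distinct.

Regard each tree as a vertex with three edges. On each line that is reached, contract to a vertex a compact segment containing all the endpoints on that line. This gives a simple bipartite planar graph with $3t$ edges and at most $t+e$ vertices. Euler's formula gives $3t\le2(t+e)$. ∎

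### 5.5 End of the proof of Theorem C

In some leaf choose a closed disc $B$ around a point of $\Lambda$, with $\mu^s(\partial B)=0$. This is possible because only countably many concentric boundaries can have positive measure. Put $B_k=f^{-k}(B)$, so that $\mu^s(B_k)=\lambda^k\mu^s(B)$.

For $r>0$, let $J_k(r)$ be the set of points of $\Lambda$, in the leaf of $B_k$, at distance at most $r$ from $\partial B_k$. The sets $f^k(J_k(r))$ lie in neighbourhoods of $\partial B$ that shrink to $\partial B$. Hence, for fixed $r$,
$$\mu^s(J_k(r))=o(\lambda^k).\tag{6}$$

*The disc $B_k$ contains many tripods.* By (6), for large $k$ the set $(B_k\cap\Lambda)\setminus J_k(R)$ has measure at least $\frac12\lambda^k\mu^s(B)$. Take a maximal $3R$-separated subset of it. The balls of radius $3R$ around these points cover the set and have bounded measure. So there are at least $c\lambda^k$ points, for some $c>0$ independent of $k$.

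The balls of radius $R$ around these points are disjoint and lie in $B_k$. By (5), $B_k$ contains at least $c\lambda^k$ disjoint tripods.

*The disc $B_k$ meets few lines.* Choose $r$ such that every point of $Z$ is within distance $r$ of $\Lambda$. A line meeting $B_k$ is properly embedded, so it meets $\partial B_k$. It therefore passes within distance $r$ of $J_k(r)$.

A maximal $1$-separated subset of $J_k(r)$ has $o(\lambda^k)$ points. This follows from (6) for $r+1$ and the lower bound on the measure of balls of radius $\frac12$. Every line meeting $B_k$ meets a ball of radius $r+1$ around one of these points.

Each such ball meets a uniformly bounded number of lines. Indeed, by compactness of $Z$ and regularity of $\psi$, distinct curves of $Z$ in a leaf are at distance at least some $\eta>0$. Balls of radius $r+1$ centred on $\Lambda$ contain a bounded number of $\eta$-separated points. Thus $B_k$ meets $o(\lambda^k)$ lines.

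Lemma 5.5 now gives $c\lambda^k=o(\lambda^k)$, a contradiction. ∎

### 5.6 Proof of Theorem D

*Part 1.* The basic set $\Lambda_p$ is neither an attractor nor a repeller. Replacing $f$ by $f^{-1}$ if necessary, assume $\dim E^u=1$.

Suppose $P_{>p}$ has at least three components, and group them into three nonempty sets $I_1,I_2,I_3$. Each is an up-set of $P$. By (F1) and (F2), the sets
$$V_i=W^s(\Lambda_p)\cap\bigcup_{q\in I_i}W^u(\Lambda_q)$$
are relatively open and invariant, and they partition $W^s(\Lambda_p)\setminus\Lambda_p$.

A minimal element $q$ of $I_i$ covers $p$, so $W^u(\Lambda_q)$ meets $W^s(\Lambda_p)$. Thus each $V_i$ is nonempty. This contradicts Theorem C.

*Part 2.* Both $X_{>s}$ and $X_{<s}$ have three components, so Part 1 excludes $X$ in dimension three.

On $\mathbb T^2$, perform three attracting and three repelling DA surgeries at six fixed points of an Anosov map, as in [I, §§2.3 and 3]. The result has three sinks, three sources and one saddle basic set, with Smale order $X$. It is structurally stable. (Alternatively, $X$ satisfies the connectivity condition of [I].)

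For $n\ge4$, take the product with a linear Anosov map of $\mathbb T^{n-2}$. Since that map is mixing, the basic sets of the product are the sets $\Lambda\times\mathbb T^{n-2}$. Taking this product preserves the order, Axioms A and B, and strong transversality.

*Part 3.* The case $n=2$ is due to [I] and [BGP], and the same product gives all $n\ge4$. Part 2 excludes $n=3$. On the circle every basic set is a sink or a source orbit, so no chain of three elements occurs. ∎

**Remark.** The bound two in Theorem D(1) is sharp. Put a diffeomorphism with a Plykin repeller and four sinks on the equator of $S^3$, make the equator normally attracting, and make the poles sources. The Plykin set becomes a saddle with two incomparable elements above it and four below it.
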